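\documentclass{amsart}
\usepackage{amssymb,mathtools}
\title[Cohomology of the Morava stabilizer group at all primes]{The mod $p$ cohomology of the Morava stabilizer group at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{letteredtheorem}{Theorem}
\renewcommand{\theletteredtheorem}{\Alph{letteredtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{conventions}[prop]{Conventions}
\newtheorem{example}[prop]{Example}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
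\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sHom}{\mathcal{H}om}
\usepackage{hyperref}
\begin{document}

\begin{abstract}
We calculate the Poincar\'e series of the cohomology of the extended Morava stabilizer group of height $n$, with trivial mod $p$ coefficients, for every height $n$ and every prime $p$. The answer is an explicit rational function. This cohomology was known to be an exterior algebra on $n$ generators when $p>n+1$. We find that this description fails for every $p\leq n+1$, and that the first extra class always lies in degree $2p-3$. The method is to carry out the Atiyah--Bott calculation on the Fargues--Fontaine curve, with $p$-torsion coefficients. We first compute the cohomology of the stack of all vector bundles. We then descend to the stable locus by Hecke modifications, using Euler classes and the action of inertia to determine every connecting homomorphism.
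\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{What is calculated here}

Let $\bD_n$ be the central division algebra over $\Q_p$ of invariant $1/n$, and let $\bS_n$ be the unit group of its maximal order. The extended Morava stabilizer group of height $n$ is $\bG_n=\bS_n\rtimes\Gal(\F_{p^n}/\F_p)$. It acts on $\F_{p^n}$ through the Galois group. In this paper we find the dimension of the continuous cohomology group $H^i(\bG_n;\F_{p^n})$ for all $i$, $n$ and $p$.

Throughout, \emph{the symbol $\equiv$ means congruence modulo $p-1$}. Put
\begin{equation}\label{def of h}
h_n=(1+t)\prod_{i=1}^n(1+t^{2i-1})
\prod_{\substack{1\leq i\leq n\\ i\equiv 0}}\frac{1+t^{2i-1}}{1-t^{2i}}
\prod_{\substack{2\leq i\leq n\\ i\equiv 1}}\frac{1+t^{2i-1}}{1-t^{2i-2}}.
\end{equation}
Call a sequence $(n_1,\dots,n_r)$ of positive integers with sum $n$ \emph{admissible} if $n_1\equiv n$ and $n_i+n_{i+1}\equiv 0$ for all $i<r$. If $n\equiv0$, put $\epsilon_r=(-1)^{r-1}$. If $n\not\equiv0$, admissible sequences have odd length, and we put $\epsilon_r=(-t)^{-(r-1)/2}$. The main theorem is the following.

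\begin{letteredtheorem}\label{thm A}
For every positive integer $n$ and every prime $p$,
\[
\sum_{i\geq0}\dim_{\F_p}H^i(\bG_n;\F_{p^n})\,t^i
=\frac1{1+t}\sum_{(n_1,\dots,n_r)}\epsilon_r\,
\frac{t^{\,2(n-n_r)+\sum_{i<k}n_in_k}\;h_{n_1}\cdots h_{n_r}}{\prod_{i=1}^{r-1}\bigl(1-t^{2(n_i+n_{i+1})}\bigr)},
\]
where the sum runs over the admissible sequences.
\end{letteredtheorem}

Kang and Salch \cite{KS} proved that $H^*(\bG_n;\F_{p^n})$ is the associated graded of a filtration on the cohomology $H^*(U(n);\F_p)$ of the unitary group, once $p$ exceeds an inexplicit bound depending on $n$. Dotto and Le Hung \cite{DL} then showed that the cohomology of $\bS_n$ is exterior for all $p>n+1$. They observe that their method, which uses Lazard's saturated groups, stops at that bound. For $p\leq n+1$, the earlier results that we know of concern small heights \cite{GSS,Henn,BGH} or degrees above the virtual cohomological dimension \cite{Henn,Sy}. Theorem \ref{thm A} covers all the remaining primes, and shows that the bound of \cite{DL} is sharp at every height.

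\begin{letteredtheorem}\label{thm B}
For all $n$ and $p$, the ring $H^*(\bG_n;\F_{p^n})$ is isomorphic to $H^*(\bS_n;\F_p)$. Furthermore:
\begin{enumerate}
\item If $p>n+1$, it is the exterior algebra $\Lambda(x_1,x_3,\dots,x_{2n-1})$.
\item If $p\leq n+1$, its Betti numbers agree with those of $U(n)$ in degrees below $2p-3$, and exceed that of $U(n)$ by one in degree $2p-3$.
\item If $p-1$ divides $n$, it is a free module over $\F_p[c_n]$, where $c_n$ is a Chern class of degree $2n$.
\end{enumerate}
\end{letteredtheorem}

Part (1) is the case treated in \cite{DL}, and we recover it by a different method. The proof also gives the Poincar\'e series of $H^*(\GL_n(\Q_p);\F_p)$ for all $n$ and $p$ (Theorem \ref{closed form}).

Two things are not done here. For $p\leq n+1$ we exhibit $H^*(\bG_n;\F_{p^n})$ as a quotient of the cohomology ring of a moduli stack, but we do not give generators and relations for it. We also do not compute the other internal degrees of $H^*(\bG_n;\F_{p^n}[u^{\pm1}])$.

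\subsection{The reduction to vector bundles}

Let $\Bun_n^d$ be the stack of vector bundles of rank $n$ and degree $d$ on the Fargues--Fontaine curve. The stable locus in $\Bun_n^{-1}$ is the classifying stack of $\bD_n^\times$. On a Riemann surface, Atiyah and Bott \cite{AB} compute the cohomology of the stable locus by starting from the stack of all bundles and removing the unstable strata. We do the same, with the Galois cohomology of $\Q_p$ in place of the cohomology of the surface. The series $h_n$ turns out to be the Poincar\'e series of $\Bun_n^d$.

\subsection{Orientations and Hecke modifications}

In \cite{AB}, the Gysin sequences split because a central circle makes each Euler class a non-zero-divisor. When $p$ is odd, $\Q_p^\times$ has no $p$-torsion, and that argument is not available. Moreover, the normal bundles of the strata are not orientable, so twisted coefficients enter the induction, and some twisted Gysin maps are zero.

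We therefore compare bundles of degrees $d$ and $d-1$ by a Hecke correspondence. In the twisted case, inertia acts through different characters on the two sides. This determines all the connecting maps, and shows that $c_n$ is a non-zero-divisor whenever $n\equiv0$. That fact is our substitute for the central circle.

\subsection{Outline of proof of the main theorem}

\begin{itemize}
\item In Section \ref{sec smooth} we show that the stacks we need are smooth for mod $p$ cohomology, and we compute their orientations. The key case is the space of sections of $\cO(2)$.
\item In Section \ref{sec bun} we compute $H^*(\Bun_n^d)$ by induction on $n$, stratifying pairs (bundle, section) by the zeros of the section.
\item In Section \ref{sec hecke} we obtain a recursion for the stacks of bundles with nonnegative slopes, ending at the stable locus in degree $-1$. We then solve it.
\item In Appendix \ref{appendix} we pass from $\bD_n^\times$ to $\bG_n$ and deduce Theorems \ref{thm A} and \ref{thm B}.
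\end{itemize}
The foundations come from the preprints \cite{Mann,HaM,HeM} on six functors and from \cite{FS,ECD}. We use neither \cite{KS} nor \cite{DL} in the proofs.

\subsection{Attributions and conventions}

The overall strategy is that of Harder--Narasimhan \cite{HN} and Atiyah--Bott \cite{AB}. The use of divisors in Section \ref{sec bun} follows the classical approach of \cite{BGL}, and the shape of the closed formula is that of Zagier \cite{Za}. In degree $d=0$, our Hecke correspondence is the isomorphism between the Lubin--Tate and Drinfeld towers, which was brought to bear on the Morava stabilizer group in \cite{BSSW}. A punctured negative Banach--Colmez space is shown to be a cohomology sphere in \cite{BMR}, where a related dichotomy modulo $p-1$ appears. Mod $p$ duality for period domains is studied in \cite{PY}, and smoothness of $\Div^1$ in a related formalism is proved in \cite{ALM}.

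\begin{conventions}\leavevmode
\begin{itemize}
\item Put $C=\mathbb{C}_p^\flat$ and $*=\Spd C$. A \emph{stack} is a small v-stack over $*$. Cohomology is \'etale cohomology, with coefficients in $\F_p$ unless others are shown. We write $q=t^2$.
\item Dimensions are normalized so that an affine line has dimension $2$.
\item We write $X_T$ for the Fargues--Fontaine curve over $T$, and $\infty$ for the divisor given by $\mathbb{C}_p$. The restriction of a bundle $\cE$ to a divisor $D$ is $\cE_D$. We write $c_i$ for $c_i(\cE_\infty)$.
\item We fix a generator of $\mu_p(\mathbb{C}_p)$, and display Tate twists only when a Galois action matters.
\item We use the following remark repeatedly. Let $M_1,M_2$ be bounded-below graded modules over connected graded-commutative $\F_p$-algebras $R_1,R_2$. \emph{If the image in $R_1$ of a homogeneous $\rho\in R_1\otimes R_2$ acts injectively on $M_1$, then $\rho$ acts injectively on $M_1\otimes M_2$.} To see this, look at the terms of lowest $M_2$-degree. We call this the \emph{leading term argument}.
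\end{itemize}
\end{conventions}

\section{Smooth stacks in mod $p$ cohomology}\label{sec smooth}

\subsection{Review of the six functors, and purity}

Fix a pseudouniformizer $\varpi\in C$. Let $\cD(Y)$ be Mann's category of solid almost $\varphi$-modules over $\cO_Y^+/\varpi$, with unit $\one$. We use the following facts.

\begin{itemize}
\item[(F1)] $\cD$ satisfies v-descent and is a six-functor formalism, compatibly with forgetting $\varphi$. The functor $f_!$ is defined for the maps called bdcs in \cite{Mann}, and equals $f_*$ for the proper ones. It extends to stacky maps by locality on source and target \cite[\S2]{HaM}, \cite[\S3.4]{HeM}. The maps to which we apply it are built from finite type analytic maps and immersions by means of smooth covers and quotients by $p$-adic Lie groups, and so lie in this class.
\item[(F2)] Overconvergent \'etale $\F_p$-complexes embed fully faithfully in $\cD(Y)$, compatibly with pullbacks, tensor products and colimits. The embedding is an equivalence on dualizable objects \cite[Theorem 3.9.23]{Mann}.
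\item[(F3)] Call $f$ \emph{smooth} if $f^!\one$ is invertible and $f^!=f^*\otimes f^!\one$, compatibly with all base changes. By (F2), $f^!\one=o_f[e]$ for a rank one local system $o_f$, the \emph{orientation}, and a locally constant integer $e$, the \emph{dimension}. Smoothness is stable under composition, v-local on the target, and smooth-local on the source \cite{HeM}. A smooth analytic map over $\Q_p$ of relative analytic dimension $m$ is smooth, with $f^!\one=\F_p(m)[2m]$ \cite{Mann}. Finally, $f$ is smooth of dimension $e$ if there are maps $f_!\one[e]\to\one$ and $\Delta_!\one\to\one[e]$, with $\Delta$ the diagonal, such that both composites $\one=\mathrm{pr}_{i!}\Delta_!\one\to\mathrm{pr}_{i!}\one[e]\to\one$ are isomorphisms \cite[Lecture V]{Six}.
\item[(F4)] For a $p$-adic Lie group $G$, the stack $BG$ is smooth of dimension $\dim G$, and $\cD(BG)$ consists of smooth representations. If $G$ is compact and torsion-free, then $f_!=f_*$ is group cohomology \cite{HaM}. For $G=\GL_n(\Q_p)$ the orientation character is trivial \cite{SS}.
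\end{itemize}

If $i\colon Z\to Y$ is a closed immersion with complement $j$, there is an excision triangle $j_!j^*\to\mathrm{id}\to i_*i^*$. Indeed, this can be checked on strictly totally disconnected spaces. There $Z$ is an intersection of clopen subsets, and $\cO^+/\varpi$ on $Z$ is the corresponding colimit. The same description shows that $i_*$ commutes with the embedding (F2).

\begin{lemma}\label{purity}
Let $Z$ be closed in a smooth stack $Y$ of dimension $e$, and let $\bM$ be a local system on $Y$.
\begin{enumerate}
\item If $Z$ is smooth of dimension $e-\delta$, then $H^*_Z(Y;\bM)\cong H^{*-\delta}(Z;\bM\otimes o_Z\otimes o_Y^{-1})$.
\item If $Z$ is locally closed in a smooth stack $Y'$ of dimension $e'$, then $H^m_Z(Y;\bM)=0$ for $m<e-e'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dualizing complex of $Z$ is $i^!o_Y[e]$, which gives (1). For (2), shrink $Y'$ so that $Z$ is closed in it, and compute the dualizing complex of $Z$ from $Y'$ as well. By (F2), $H^m_Z(Y;\bM)$ is then an $\mathrm{Ext}^{m-e+e'}$ between two \'etale sheaves on $Y'$.
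\end{proof}

In case (1), a \emph{Thom class} is a class corresponding to a unit of $H^0(Z)$. Its restriction to $Z$ is the \emph{Euler class}. If the Euler class acts injectively, then the \emph{Gysin map} $H^*_Z(Y;\bM)\to H^*(Y;\bM)$ is injective. We use two formal properties.

\begin{itemize}
\item Thom classes pull back to Thom classes along smooth maps. For a pair that is smooth over $T$, they also do so under any base change of $T$. For $Z\subseteq W\subseteq Y$, the product of Thom classes for $W\subseteq Y$ and $Z\subseteq W$ is a Thom class for $Z\subseteq Y$.
\item If $\pi\colon Y'\to Y$ is smooth of dimension $e$, and $Z\subseteq Y'$ is closed and proper over $Y$, there is a trace $\pi_*\colon H^{*+e}_Z(Y';o_\pi\otimes\bM)\to H^*_{\pi(Z)}(Y;\bM)$. It is $H^*(Y)$-linear and commutes with every base change. It is an isomorphism if $Z\to Y$ is a closed immersion.
\end{itemize}

Call a smooth map $f$ \emph{acyclic} if $f_!f^!\one\to\one$ is an isomorphism. Such a map induces isomorphisms in cohomology after any base change. Acyclicity is v-local on the target. If $g$ is an acyclic surjection, then $f$ is acyclic if and only if $fg$ is. The projective bundle formula holds by (F2) and (F3). Hence, by excision, vector bundles on untilts over $\Q_p$ are acyclic.

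\subsection{Banach--Colmez spaces and the stack of bundles}

For a bundle $\cV$ on $X_T$, let $\bH^0(\cV)$ and $\bH^1(\cV)$ be its cohomology v-sheaves over $T$, and let $\bR(\cV)$ be the stack of $\cV$-torsors. We recall the following from \cite[Chapters II and III]{FS}.

\begin{itemize}
\item Over a geometric point, bundles are direct sums of the stable bundles $\cO(\lambda)$. Harder--Narasimhan (HN) polygons are semicontinuous, and the HN filtration exists in families with constant polygon. Semistable loci are classifying stacks of automorphism groups.
\item $(\bH^0(\cV)\setminus0)/\Q_p^\times$ is proper over $T$.
\item If the slopes of $\cV$ are nonnegative, then $\bH^1(\cV)=0$. If they are negative, then $\bR(\cV)=\bH^1(\cV)$ is separated.
\end{itemize}

\begin{lemma}\label{O(2)}
The map $f\colon V=\bH^0(\cO(2))\to*$ is acyclic of dimension $3$.
\end{lemma}
\begin{proof}
Put $\Lambda=\cO_C/\varpi$. The group $B=\bH^0(\cO(1))$ is the perfectoid open disc $|z-1|<1$ under multiplication. Its complement in $\bP^1$ is the closure of a closed disc. By excision, its compactly supported cohomology is $M[-1]$, where $M\subseteq\Lambda[(1-z)^{-1/p^\infty}]$ consists of the functions vanishing at infinity.

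The module $M$ is spanned by the functions $z^a/(1-z^{p^k})$, with $a\in\Z[1/p]$ and $0\leq a<p^k$. Expand these at $z=0$, and regard the coefficient of $z^\xi$ as a function of $\xi$. This sends $z^a/(1-z^{p^k})$ to the indicator function of $a+p^k\Z_p$, and identifies $M$ with $C_c^\infty(\Q_p,\Lambda)$. Translation by $\varepsilon\in B(C)$ becomes multiplication by $\xi\mapsto\varepsilon^\xi$.

A sequence $0\to\cO\to\cO(1)^2\to\cO(2)\to0$ gives $V=B^2/\Q_p$. Here $\Q_p$ translates by the powers of a pair $(\varepsilon_1,\varepsilon_2)$ that is linearly independent over $\Q_p$. Since $B\Q_p$ is the colimit of the \'etale maps $Bp^{-m}\Z_p\to Bp^{-m-1}\Z_p$, we get
\[
f_!\one=\colim_m R\Gamma\bigl(p^{-m}\Z_p,\,C_c^\infty(\Q_p^2,\Lambda)\bigr)[-2],
\]
with corestrictions as transition maps. The generator $p^{-m}$ acts by $1+g^{1/p^m}$, where $g(\xi)=\varepsilon_1^{\xi_1}\varepsilon_2^{\xi_2}-1$. On a compact open subset of $\Q_p^2\setminus0$, the function $g$ divides a fixed pseudouniformizer $\varpi'$. The functions on that subset therefore contribute cohomology killed by $\varpi'^{1/p^m}$, which is almost zero in the colimit. What remains is the value at $\xi=0$, a trivial representation. For it, corestriction is zero on $H^0$ and bijective on $H^1$. Thus $f_!\one\cong\one[-3]$.

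Evaluation at three distinct points of $X_C$ embeds $V$ as a closed subgroup of a product of three affine lines. Let $K$ be the preimage of the closure of the unit polydisc. Then $K$ is proper, the sets $p^mK$ intersect in $\{0\}$, and their interiors cover $V$. Let $F\in\cD(*)$ be the cohomology of $V$ with supports in $K$. Multiplication by $p$ gives an endomorphism $\theta$ of $F$, with $\lim_\theta F=0^!\one$ and $\colim_\theta F=f_!\one$. On $f_!\one$, it acts by a scalar $\lambda\in\F_p^\times$.

The fibre of $\theta-\lambda$ on $F$ is a complex on which $\theta$ is invertible. It is therefore also the fibre of $\theta-\lambda$ on the limit and on the colimit. So the identity of $f_!\one$ lifts to $0^!\one$. This gives a map $0_*\one\to\one[3]$ that becomes an isomorphism under $f_!$. Its pullback along subtraction $V\times V\to V$ satisfies the criterion in (F3), with trace the isomorphism $f_!\one[3]\cong\one$.
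\end{proof}

For $\cE$ of degree $d$, the sheaf $\Hom(\det\cE,\cO(d))$ is a rank one $\Q_p$-local system. A continuous character $\chi$ of $\Q_p^\times$ with values in a finite field of characteristic $p$ turns it into a local system $\chi(\cE)$. For the character $u\mapsto u|u|\bmod p$, we write $\bL(\cE)$ or $\bL$. Note that $\bL^{p-1}$ is trivial. Similarly, the valuation defines a class $y\in H^1(\Bun_n)$ with $y^2=0$.

Let $\Hk$ be the stack of inclusions $\cE'\subset\cE$ of rank $n$ bundles whose cokernel is a line bundle on $\infty$. It is a $\bP^{n-1}$-bundle over $\Bun_n$ via either $\cE$ or $\cE'$. Since $\Hom(\cO(\infty),\cO(1))=\Q_p(1)$, we have a Galois-equivariant isomorphism
\begin{equation}\label{hecke twist}
\bL(\cE)\cong\bL(\cE')(1).
\end{equation}

\begin{definition}
For $d\geq0$, let $\cN_{n,d}\subseteq\Bun_n^d$ be the open substack of bundles with all slopes $\geq0$. Let $\cN_{n,-1}\subseteq\Bun_n^{-1}$ be the stable locus.
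\end{definition}

Thus $\cN_{n,0}=B\GL_n(\Q_p)$ and $\cN_{n,-1}\cong B\bD_n^\times$. If $\cE\in\cN_{n,d}$ with $d>0$, some modification $\cE'$ lies in $\cN_{n,d-1}$. To find one, choose a functional on $\cE_\infty$ that is nonzero on the part of positive slope.

\begin{prop}\label{smoothness}
Let $\cV$ be a bundle on $X_T$ of rank $r$ and degree $e$.
\begin{enumerate}
\item $\bR(\cV)\to T$ is acyclic of dimension $r-2e$, with orientation $\bL(\cV)^{-1}$.
\item If the slopes of $\cV$ are $\geq2$, then $\bH^0(\cV)\to T$ is acyclic of dimension $2e-r$, with orientation $\bL(\cV)$.
\item $\Bun_n^d$ is connected and smooth of dimension $n^2$, with trivial orientation. The HN stratum whose graded pieces have ranks $n_i$ and degrees $d_i$ is smooth, of codimension $\sum_{i<k}\bigl(n_in_k+2(d_in_k-d_kn_i)\bigr)$.
\end{enumerate}
\end{prop}
\begin{proof}
We treat orientations last. In (2), by the remark above, $\cV$ is obtained v-locally from $\cO(2)^r$ by a chain of modifications through bundles with slopes $\geq2$. At each step, $\bH^0(\cV)$ is a $\bH^0(\cV')$-torsor over a line bundle. So (2) follows from Lemma \ref{O(2)}. In that case $T\to\bR(\cV)$ is an $\bH^0(\cV)$-torsor, which gives (1). For any modification, $\bR(\cV')\to\bR(\cV)$ is a torsor under a line bundle. Applying this to the chain from $\cV$ to $\cV(M\infty)$ gives (1) in general.

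The stack $\cN_{n,0}$ is smooth of dimension $n^2$. For $d>0$, the projective bundle over $\cN_{n,d-1}$ in $\Hk$ is a smooth cover of $\cN_{n,d}$. Hence every $\cN_{n,d}$ is smooth of dimension $n^2$, and the twists of these stacks cover $\Bun_n$. An HN stratum is a tower of stacks $\bR(\cV)$ over a product of semistable loci, which gives its codimension.

Unstable strata have codimension at least $3$. So a local system on $\Bun_n^0$ has the same sections as its restriction to $B\GL_n(\Q_p)$. Suppose that a rank one local system on $\Bun_n$ has isomorphic pullbacks to $\Hk$ along the two projections. Then its sections on consecutive components agree, so it is trivial as soon as it is trivial on $B\GL_n(\Q_p)$. The same argument shows that each $\Bun_n^d$ is connected.

Apply this first to the orientation of $\Bun_n$, using (F4). Next, the orientation of the group stack $\bR(\cV)$ is pulled back from $T$, and we may take $T=\Bun_r$. It is unchanged by modifications, as is $\bL$. For $\cV=W\otimes_{\Q_p}\cO$ we have $\bR(\cV)=BW$. Its orientation is dual to the colimit under corestriction of $H^r(W_0,\F_p)$, over lattices $W_0\subset W$. An element $g\in\GL(W)$ acts on that dual by $\det g\,|\det g|\bmod p$, as one checks on diagonal matrices. So the orientation is $\bL(\cV)^{-1}$. The orientation in (2) is its inverse.
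\end{proof}

The strata having a slope $<\mu$ have codimension at least $2(d-n\mu)$. Hence, in any fixed range of degrees, $\Bun_n^d$ has the cohomology of each sufficiently large finite open union of strata. It also has the cohomology of $\cN_{n,d}$ in that range when $d\gg0$.

Suppose that $\cV$ has slopes $\geq2$ and $\cV(-M\infty)$ has negative slopes. Multiplicativity of Thom classes in the sequence $0\to\bH^0(\cV)\to\bH^0(\cV_{M\infty})\to\bH^1(\cV(-M\infty))\to0$ gives, up to a unit,
\begin{equation}\label{euler divides}
e\bigl(\bH^0(\cV)\bigr)\cdot e\bigl(\bH^1(\cV(-M\infty))\bigr)=c_r(\cV_\infty)^M ,
\end{equation}
where $e$ denotes the Euler class of the zero section.

\subsection{The K\"unneth formula and the action of inertia}

Fix an element $\sigma$ of the inertia group of $\Q_p$ that acts on $\mu_p$ through a generator of $\F_p^\times$. It acts on $C$, and hence on the cohomology of all the stacks above.

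\begin{lemma}\label{kunneth}
Let $Y\subseteq\Bun_n^d$ be open and $Z\subseteq Y$ be closed, both unions of HN strata. Then $H^*_Z(Y;\chi)$ is finite-dimensional in each degree, and satisfies the K\"unneth formula for products with any stack. Moreover, $\sigma$ acts trivially on it.
\end{lemma}
\begin{proof}
For a smooth $f\colon Y\to*$, the object $f_!(\chi^\vee\otimes f^!\one)$ corepresents the cohomology of $Y$ after any base change. For the first two claims, it suffices to show that this object is a sum of shifts $\one[i]$ with $i\geq0$, each occurring finitely often. By excision and Proposition \ref{smoothness}, we reduce to $BG$, where $G$ is a product of inner forms of general linear groups and the coefficients are a character.

The action of $G$ on its extended building reduces us to compact open subgroups. Passing to homotopy orbits by a finite group reduces us to torsion-free ones. For these the object is dualizable by (F4), and (F2) applies.

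Now $Y$, $Z$ and $\chi$ are defined over $k=\overline\F_p$. By the K\"unneth formula, the relative cohomology v-sheaves over $\Spd k$ become finite and constant over $\Spd C$. Their descent data are thus locally constant matrices on $\Spd C\times_k\Spd C$. This space is connected \cite[Theorem 19.5]{ECD}. The matrices are the identity on the diagonal, and therefore also on the graph of $\sigma$.
\end{proof}

\section{The cohomology of the stack of all bundles}\label{sec bun}

\subsection{Divisors}

Let $\Div^k=(\bH^0(\cO(k))\setminus0)/\Q_p^\times$ be the space of effective divisors of degree $k$. It is proper, and it is the $k$th symmetric power of $\Div^1$ \cite{Fa}. On it we write $\bL$ for $\bL(\cO(D))$.

We have $\Bun_1^d=B\Q_p^\times$. Its cohomology vanishes for $\chi\neq1$, and has Poincar\'e series $h_1$ for $\chi=1$. If $p$ is odd, it is $\Lambda(y,x_1)$, and $c_1=0$ by Lemma \ref{kunneth}, because $c_1$ is an invariant class with coefficients in $\F_p(1)$. If $p=2$, it is $\Lambda(y,x_1)\otimes H^*(\{\pm1\})$. In that case $c_1$ restricts nontrivially to $\{\pm1\}$, so it is a non-zero-divisor.

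\begin{lemma}\label{div}
The space $\Div^k$ is smooth of dimension $2k$, with orientation $\bL$. Let $\alpha=1$ if $j\equiv1$ and $\alpha=0$ otherwise. Let $\beta=1$ if $j\equiv0$ and $\beta=0$ otherwise. Then
\begin{equation}\label{zeta}
\sum_{k,i}\dim H^i(\Div^k;\bL^j)\,v^kt^i=\frac{(1+vt)^{1+\alpha+\beta}}{(1-vq)^\alpha(1-v)^\beta}.
\end{equation}
For odd $p$, the map $H^*(\Bun_1^k)\to H^*(\Div^k)$ is surjective.
\end{lemma}
\begin{proof}
For $k\geq2$, the space $\Div^k$ is the complement of the zero section in $\bH^0$ of the universal line bundle. This gives smoothness and the orientation. It also gives the Gysin sequence
\[
H^{*-2k+1}(\Bun_1^k;\bL^{j-1})\longrightarrow H^*(\Bun_1^k;\bL^j)\longrightarrow H^*(\Div^k;\bL^j).
\]
For odd $p$, at least one of the first two terms is zero. For $p=2$, the first map is injective by \eqref{euler divides}. In both cases we obtain the coefficient of $v^k$ in \eqref{zeta}.

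The locus $\mathrm{Conf}_k\subseteq(\Div^1)^k$ of distinct points is \'etale over $\Div^k$, so it is smooth for $k\geq2$. The surjection $\mathrm{Conf}_3\to\Div^1$ is open in $\Div^1\times\mathrm{Conf}_2$, so it is smooth. Hence $\Div^1$ is smooth of dimension $2$. Its orientation agrees with $\bL$ on $\mathrm{Conf}_3$. The complement of $\mathrm{Conf}_3$ has codimension $2$, so they agree everywhere.

Finally, $\Div^1$ has the same \'etale site as $X_C$, with $\bL$ corresponding to $\mu_p$. Over the completed cyclotomic field, $X_C$ becomes perfectoid. Its tilt is the base change of the Fargues--Fontaine curve for $\F_p((z))$ to $\F_p((z^{1/p^\infty}))$. The coherent cohomology of that tilt is $\F_p((z^{1/p^\infty}))$ in degree $0$ \cite[\S II.2]{FS}. The Artin--Schreier sequence and descent along $\Z_p^\times$ now give $H^*(\Div^1;\bL^j)=H^*(\Q_p;\F_p(j))$.

By local duality and the Euler characteristic formula, this has Poincar\'e series $\beta+(1+\alpha+\beta)t+\alpha q$, as required. The map $H^1(\Bun_1^1)\to H^1(\Div^1)$ is injective, since the punctured disc is connected. For odd $p$, a count of dimensions then gives surjectivity.
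\end{proof}

\subsection{Stratifying by the zeros of a section}

Write $\cH_n=H^*(\Bun_n^d)$, suppressing $d$ when it does not matter.

\begin{theorem}\label{bun thm}
The following hold for all $n$ and $d$.
\begin{enumerate}
\item $H^*(\Bun_n^d;\chi)=0$ for $\chi\neq1$.
\item $\cH_n$ has Poincar\'e series $h_n$, and it is an acyclic complex under multiplication by $y$.
\item For any fixed bundle $\cQ_0$ of rank $b<n$, the map $\cH_n\to\cH_{n-b}$ induced by $\cF\mapsto\cF\oplus\cQ_0$ is surjective.
\item If $n\equiv0$, then $c_n$ is a non-zero-divisor in $\cH_n$.
\end{enumerate}
\end{theorem}

We have seen the case $n=1$, and we proceed by induction. Let $n\geq2$, and fix a bound $\nu$. \emph{Until the end of this section, we work in cohomological degrees $\leq\nu$, with $d$ sufficiently large.} This loses nothing, since we may twist by line bundles.

Let $\cP=\cP_n$ be the stack of pairs $(\cE,s)$, where $\cE\in\Bun_n^d$ has slopes $\geq\nu+2$ and $s$ is a fibrewise nonzero section. By Proposition \ref{smoothness}, $\cP$ is smooth of dimension $n^2+2d-n$, with orientation $\bL(\cE)$. It has the same cohomology as $\Bun_n^d$.

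The locus $\{s|_D=0\}\subseteq\Div^k\times\cP$ is proper over $\cP$. So the locus $\cP^{\leq k}$ where $s$ has at most $k$ zeros is open. Over $\cP^{\leq k}$, the locus $\{s|_D=0\}$ is proper and injective on geometric points. It is therefore a closed substack $\cP^k\subseteq\cP^{\leq k}$.

This substack is open in the stack $R_k$ of extensions $0\to\cO(D)\to\cE\to\cQ\to0$, where $D\in\Div^k$ and $\cQ\in\Bun_{n-1}^{d-k}$ has slopes $\geq\nu+2$. By Proposition \ref{smoothness} and Lemma \ref{div}, $\cP^k$ is smooth of codimension $2k(n-1)$ in $\cP$. Moreover, $o_{\cP^k}\otimes o_\cP^{-1}=\bL(\cO(D))^{1-n}$. In particular, only the strata with $k\leq\nu$ matter.

The inclusion $\cP^k\subseteq R_k$ is an isomorphism in cohomology. Indeed, stratify its complement by the HN type of $\cE$. The types that occur have nonnegative slopes, one of which is $<\nu+2$, so their codimension $\gamma$ in $\Bun_n^d$ tends to infinity with $d$. The corresponding stratum of $R_k$ is locally closed in $\bH^0(\cE(2\infty))$ over the HN stratum. That stack is smooth of dimension $\dim\cP+4n-\gamma$, so Lemma \ref{purity}(2) applies.

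The stack $R_k$ is acyclic over the stack of pairs $(D,\cQ)$. We thus obtain Gysin maps of degree $2k(n-1)$,
\[
G_k\colon H^*(\Div^k;\bL^{1-n}\chi)\otimes H^*(\Bun_{n-1}^{d-k};\chi)\longrightarrow H^*(\cP^{\leq k};\chi).
\]
Part (1) of the theorem follows by induction. From now on $\chi=1$.

We need a formula for $G_k$. On $\Div^k\times\Bun_n$, the group $\bH^0(\cE_D)$ is v-locally an iterated extension of vector bundles. It is acyclic of dimension $2kn$, with orientation $\bL(\cO(D))^n$. Write $e(\cE_D)$ for its Euler class. For any family of pairs, let $\tau_k(\cE,s)$ be the pullback of its Thom class along $s|_D$.

On $\Div^k\times\cP$ the map $s\mapsto s|_D$ is smooth, since $\cE(-D)$ has slopes $\geq2$. So $\tau_k$ is a Thom class there. With $\pi$ the projection along $\Div^k$, we get
\begin{equation}\label{gysin formula}
G_k(z)=\pi_*\bigl(\tau_k(\cE,s)\,z\bigr).
\end{equation}
If $s$ lies in a subbundle $\cE_1$ with quotient $\cE_0$, multiplicativity gives
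\begin{equation}\label{excess}
\tau_k(\cE,s)=e(\cE_{0,D})\,\tau_k(\cE_1,s).
\end{equation}

\subsection{The Gysin maps are injective}

\begin{proof}[Proof of Theorem \ref{bun thm}]
We prove by induction that every $G_k$ is injective, together with (4). First we explain why this gives (2) and (3).

If the $G_k$ are injective, then $\cH_n$ is filtered, with graded pieces the sources of the $G_k$. By \eqref{zeta} with $j=1-n$ and $v=q^{n-1}$, its Poincar\'e series is $h_n$. Each graded piece is acyclic under $y$, being a tensor product of complexes with one acyclic factor. This proves (2).

Also, $\cH_n\to H^*(\cP^0)=\cH_{n-1}$ is surjective, and it is induced by $\cF\mapsto\cF\oplus\cO$. After twisting, we get surjectivity of the map induced by $\cF\mapsto\cF\oplus\cO(e)$, for any given $\deg\cF$ and some $e$. But the image of this map does not depend on $e$. Indeed, the inclusion $\cF\oplus\cO(e)\subset\cF\oplus\cO(e)(\infty)$ defines a map to $\Hk$ that kills the hyperplane class. The ring $H^*(\Hk)$ is generated by that class over either copy of $\cH_n$. Part (3) follows, because $\Bun_b$ has connected components of each degree, so that $\cQ_0$ may be taken to be a sum of line bundles.

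\smallskip
\emph{Case 1: $2\leq n\leq p-1$.} Here $p$ is odd. For $2\leq i\leq p-2$, the space $H^*(\Div^1;\bL^{1-i})$ is spanned by a class $\xi_i$ of degree $1$. In every rank, put $x_{2i-1}=\pi_*(\xi_i\,c_i(\cE_D))$, and pull $y$ and $x_1$ back along the determinant. These classes are unchanged by adding a fixed line bundle to $\cE$. This follows from the Whitney formula and the vanishing of $H^3(\Div^1;\bL^j)$.

Let $E_i=\Lambda(y,x_1,\dots,x_{2i-1})$, and assume inductively that $E_{n-1}\to\cH_{n-1}$ is an isomorphism. Filtering by the degree on $\Div^k$ shows that the source of $G_k$ is a free $E_{n-1}$-module on the classes $\xi\otimes1$, where $\xi$ runs through a basis. By \eqref{gysin formula}, $G_k(\xi\otimes1)$ is the restriction of
\[
\theta_k(\xi)=\pi_*\bigl(\xi\,e(\cE_D)\bigr)\in\cH_n .
\]
So the whole image of $G_k$ extends to $\cP$. By induction on $k$, every class on $\cP^{\leq k}$ extends to $\cP$. Hence all the $G_k$ are injective, and $\cH_n$ is free over $E_{n-1}$ on the $\theta_k(\xi)$. For $n\leq p-2$, this basis is $\{1,x_{2n-1}\}$ by \eqref{zeta}, so $\cH_n=E_n$.

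For $n=p-1$, let $\iota\colon\Div^k\to\Div^{k+1}$ be the map adding $\infty$. Since $c_1=0$ on $\Bun_1$, we have $\iota^*e(\cE_D)=c_n\,e(\cE_D)$. Therefore $c_n\theta_k(\xi)=\theta_{k+1}(\iota_*\xi)$. The map $\iota_*$ is Poincar\'e dual to $\iota^*$ on untwisted cohomology, which is surjective by Lemma \ref{div}. So $\iota_*$ is injective, and (4) follows.

\smallskip
\emph{Case 2: $n\geq p$.} Write $n=n_0+r$, with $n_0\equiv0$ and $1\leq r\leq p-1$. We add to the induction the statement that direct sum induces an injection
\begin{equation}\label{detection}
\cH_n\longrightarrow\prod_{d_0+d_1=d}H^*(\Bun_{n_0}^{d_0})\otimes H^*(\Bun_r^{d_1}).
\end{equation}
When $r=p-1$, this implies (4), because $c_n$ maps to $c_{n_0}\otimes c_r$.

If $\cE_0$ has rank $n_0$, then $e(\cE_{0,D})$ restricts to $c_{n_0}^k$ at $D=k\infty$. By (4) in rank $n_0$ and the leading term argument, multiplication by $e(\cE_{0,D})$ is injective on each of the tensor products below.

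Suppose that $r=1$. Apply \eqref{excess} on $\cP^k$, with $\cE_1=\cO(D)$. We find that $G_k(z)$ restricts on $\cP^k$ to $\lambda\,e(\cQ_D)z$, where $\lambda=\pi_*\tau_k(\cO(D),1)\in H^0(\Div^k)=\F_p$.

To see that $\lambda\neq0$, evaluate it at a sum of $k$ distinct points. There $\Div^k$ is \'etale locally a product, so we reduce to $k=1$. In that case, $\tau_1$ lies in a one-dimensional local cohomology group, on which $\pi_*$ is injective. It maps to the Kummer class of $\cO(1)$ in $H^2(X_C;\mu_p)$, which is nonzero since $\mathrm{Pic}(X_C)=\Z$.

Hence $G_k$ is injective, and every nonzero class of $\cH_n$ is nonzero on some $\cP^k$. The split extensions carry all the cohomology of $R_k$, so \eqref{detection} is injective.

Suppose that $r\geq2$, and let $z\neq0$ be in the source of $G_k$. By \eqref{detection} in rank $n-1$, some splitting $\cQ=\cE_0\oplus\cQ_1$, of ranks $n_0$ and $r-1$, detects $z$. In degrees $\leq\nu$, finitely many splittings suffice for each residue of $d-k$ modulo $n-1$. Since $d$ is large, we may therefore take both summands to have large degree.

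Let $g$ be the map $(\cE_0,(\cE_1,s))\mapsto(\cE_0\oplus\cE_1,s)$ to $\cP_n$, where $\cE_0$ has slopes $\geq\nu+2$ and $(\cE_1,s)\in\cP_r$. By \eqref{gysin formula} and \eqref{excess},
\[
g^*G_k(z)=(\mathrm{id}\otimes G_k^{(r)})\bigl(e(\cE_{0,D})\,g^*z\bigr),
\]
where $G_k^{(r)}$ is the Gysin map in rank $r$. This is nonzero by Case 1. So $G_k$ is injective. Any nonzero class of $\cH_n$ restricts to a nonzero $G_k(z)$ for the least $k$ at which it survives. Since $g$ factors through the direct sum map, \eqref{detection} is injective.
\end{proof}

\section{Hecke modifications and the stable locus}\label{sec hecke}

\subsection{A stratification of the Hecke stack}

Fix $n$ and $d\geq0$. Let $\bP_d\subseteq\Hk$ be the locus where $\cE\in\cN_{n,d}$, and let $\bP'_{d-1}$ be the locus where $\cE'\in\cN_{n,d-1}$. Let $Y_d$ and $Y'_{d-1}$ be the $\mathbb{G}_m$-torsors over them that trivialize $\cE/\cE'$. Each of these torsors is the complement of the zero section in a rank $n$ vector bundle, over $\cN_{n,d}$ and $\cN_{n,d-1}$ respectively. The Euler classes are $\pm c_n$.

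On $\bP_d$, every quotient bundle of $\cE'$ has degree $\geq-1$. So either $\cE'\in\cN_{n,d-1}$, or for a unique $b$ with $1\leq b<n$ there is an exact sequence
\[
0\to\cF\to\cE'\to\cQ\to0,\qquad \cF\in\cN_{a,d},\quad\cQ\in\cN_{b,-1},\quad a=n-b.
\]
Let $S_b$ be the stack of such extensions. Put $U_b=\cN_{n,d-1}\cup\bigcup_{b'\geq b}S_{b'}$, an open substack of $\Bun_n^{d-1}$.

Over $U_b$, the stack $S_b$ classifies nonzero maps from $\cE'$ to a bundle in $\cN_{b,-1}$. It is proper over $U_b$ and injective on geometric points, so it is a closed substack. By Proposition \ref{smoothness}, it is smooth of codimension
\[
\delta_b=ab+2a+2bd .
\]
Moreover,
\begin{equation}\label{stratum}
H^*_{S_b}(U_b;\bL^j)\cong\bigl(H^*(\cN_{a,d};\bL^{j-b})\otimes H^*(\cN_{b,-1};\bL^{j+a})\bigr)[-\delta_b].
\end{equation}

Given $\cE'$, a modification $\cE$ is a line in $\cE'_\infty$. If $\cE'\in\cN_{n,d-1}$, then $\cE$ always lies in $\cN_{n,d}$. If $\cE'\in S_b$, it does so exactly when the line is not contained in $\cF_\infty$. In that case $\cE/\cF\cong\cO^b$.

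Hence $\bP'_{d-1}$ is open in $\bP_d$, and its complement is the union of strata $\Sigma_1,\dots,\Sigma_{n-1}$. Each $\Sigma_1\cup\dots\cup\Sigma_b$ is closed, and $\Sigma_b$ is an affine bundle over the projective bundle of $\cQ_\infty$ on $S_b$. The same description applies to $Y'_{d-1}\subseteq Y_d$, with $\cQ_\infty\setminus0$ in place of the projective bundle.

In either case, write $L_b$ for the local cohomology along $\Sigma_b$, with coefficients $\bL(\cE')^j$. It is given by \eqref{stratum}, with $\cN_{b,-1}$ replaced by the corresponding bundle over it. The Euler class of $\Sigma_b$ is pulled back from that of $S_b$.

\subsection{The Thom classes of the strata}

Let $Z_b\subseteq\Bun_n^{d-1}$ be the closed locus of bundles having a slope $\leq-1/b$. It is disjoint from $\cN_{n,d-1}$, and $Z_b\cap U_1=S_1\cup\dots\cup S_b$.

\begin{prop}\label{thom prop}
\leavevmode
\begin{enumerate}
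\item The Euler class of $S_b$ divides a power of $\rho=c_{ab}(\Hom(\cF_\infty,\cQ_\infty))$.
\item Suppose that $b\not\equiv0$ and that $\cH_a\to H^*(\cN_{a,d})$ is surjective. Then the restriction $H^*_{Z_b}(\Bun_n^{d-1};\bL^b)\to H^*_{S_b}(U_b;\bL^b)$ is surjective.
\end{enumerate}
\end{prop}
\begin{proof}
Let $U\supseteq U_b$ be any finite open union of HN strata. On $U\times\cN_{b,-1}$, put $\cV=\sHom(\cE',\cQ)$, and choose $M$ such that $\cV(-M\infty)$ has negative slopes. Consider the connecting map
\[
\partial\colon A=\bH^0(\cV_{M\infty})\longrightarrow N=\bH^1(\cV(-M\infty)),
\]
whose kernel is $\bH^0(\cV)$. Let $\kappa$ be the pullback to $A\setminus0$ of the Thom class of the zero section of $N$. It has coefficients in $\bL(\cE')^b\bL(\cQ)^{-n}$.

The projection $\pi\colon A\setminus0\to U$ is smooth, with trivial orientation. The support $\bH^0(\cV)\setminus0$ of $\kappa$ is proper over $U$, with image $Z_b\cap U$. Over $U_b$, this support is $S_b$. A count of degrees shows that $\pi_*\kappa=\lambda_1\tau$ over $U_b$, where $\tau$ is a Thom class of $S_b$ and $\lambda_1\in\F_p$.

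Let $\cM=\bH^1(\sHom(\cF,\cQ))$ be the stack of opposite extensions $0\to\cQ\to\cE'\to\cF\to0$, over $\cN_{a,d}\times\cN_{b,-1}$. It maps to $U_b$. The preimage of $S_b$ is the zero section, since a nonzero map $\cE'\to\cQ$ splits the extension. The zero section has codimension $\delta_b$. So $\tau$ pulls back to $\lambda_2$ times its Thom class, for some $\lambda_2\in\F_p$.

We claim that $\lambda_1\lambda_2\neq0$, and first deduce the proposition from this. The Euler class of $S_b$ is then a unit times that of $\cM$, so (1) follows from \eqref{euler divides}. For (2), take $\xi\in H^*(\cN_{b,-1};\bL^n)$. The class $\pi_*(\xi\kappa)\in H^*_{Z_b}(U;\bL^b)$ restricts to $\lambda_1(1\otimes\xi)$ in \eqref{stratum}. By Theorem \ref{bun thm}(3) and the hypothesis, the classes $1\otimes\xi$ generate \eqref{stratum} as an $\cH_n$-module. Since $U$ can be arbitrarily large, (2) follows.

To prove the claim, restrict to the fibre $\cM_0$ of $\cM$ over a point $(\cF_0,\cQ_0)$. It suffices to show that $\kappa$ becomes a Thom class of its support, which is now a single point. Here $\cV$ is an extension of $\cV_2=\sHom(\cQ_0,\cQ)$ by $\cV_1=\sHom(\cF_0,\cQ)$. Correspondingly, $A$ is an extension of $A_2$ by $A_1$, and $N$ is an extension of $N_2$ by $N_1$.

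Let $\bD=\mathrm{End}(\cQ_0)$. From now on, let $A_i$ and $N_i$ denote the fibres at $\cQ=\cQ_0$, with their actions of $\bD^\times$. Then $N_2=A_2/\bD$, and the second component of $\partial$ is
\[
\partial_2\colon[A_2/\bD^\times]\longrightarrow[A_2/(\bD\rtimes\bD^\times)] .
\]

\emph{Step 1: near the point $[\bD^\times/\bD^\times]$, the map $\partial_2$ pulls the Thom class back to a Thom class.} Put $\Lambda_0=p^2\cO_\bD$, $K=1+\Lambda_0$ and $\Gamma=\Lambda_0\rtimes K$. Let $\Gamma_1\subseteq\Gamma$ be the stabilizer of $1\in A_2$. \'Etale locally, $\partial_2$ is the map $[A_2/K]\to[A_2/\Gamma]$, and the zero section is $[(1+\Lambda_0)/\Gamma]=B\Gamma_1$.

The trace of its Thom class along $[A_2/\Gamma]\to B\Gamma$ is a class $\eta\in H^{b^2}(\Gamma)$. It satisfies $\int_\Gamma\eta z=\int_{\Gamma_1}z$ up to sign, for all $z\in H^*(\Gamma)$. Since traces commute with base change, it suffices to show that $\eta|_K\neq0$.

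The groups $\Gamma$, $\Gamma_1$ and $K$ are uniform, so their cohomology rings are exterior on $H^1$ \cite{La}. The kernel $J$ of the surjection $H^1(\Gamma)\to H^1(\Gamma_1)$ has dimension $b^2$. By the integral formula, $\eta\neq0$ and $J\eta=0$. Hence $\eta$ spans the top exterior power of $J$. Since $\Gamma=K\Gamma_1$, the space $J$ maps isomorphically to $H^1(K)$. So $\eta|_K\neq0$.

\emph{Step 2.} The restriction of $A$ to $\cM_0$ is smooth over $[A_2/\bD^\times]$. Let $W$ be its fibre over $[\bD^\times/\bD^\times]$, which contains the support of $\kappa$. By Step 1, the Thom class of $N_1\subseteq N$ pulls back, near $W$, to a Thom class of $W$.

Now $W$ classifies extensions together with a retraction onto $\cQ_0$ over $M\infty$. The map $\partial\colon W\to N_1$ is a map of $A_1$-torsors over $\cM_0=\bH^1(\cV_1)$, covering plus or minus the identity. It is therefore an isomorphism. By multiplicativity, $\kappa$ is a Thom class of the point.
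\end{proof}

On fixing $\cQ$, the class $\rho$ restricts to $\pm c_a(\cF_\infty)^b$. On fixing $\cF$, it restricts to $c_b(\cQ_\infty)^a$. Part (1) and the leading term argument therefore give the following criterion.

\begin{itemize}
\item[($\dagger$)] The Gysin map of $\Sigma_b$ is injective if $c_a$ acts injectively on the first tensor factor of $L_b$, or if $c_b$ acts injectively on the second.
\end{itemize}

\subsection{The connecting homomorphisms}

For $d\geq-1$, let $u^j_{n,d}$ be the Poincar\'e series of $H^*(\cN_{n,d};\bL^j)$.

\begin{theorem}\label{hecke thm}
The following hold for all $n\geq1$ and $d\geq-1$.
\begin{enumerate}
\item $H^*(\cN_{n,d};\chi)=0$ if $\chi(p)\neq1$. Also, $H^*(\cN_{n,d};\bL^j)=0$ if $n\not\equiv0$ and $j\not\equiv0$.
\item The map $\cH_n\to H^*(\cN_{n,d})$ is surjective, and its target is acyclic under $y$. For $d\geq0$,
\begin{equation}\label{rec 1}
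(1-q^n)(u^0_{n,d}-u^0_{n,d-1})=\sum_{a+b=n}t^{\delta_b}(1-q^b)\,u^{-b}_{a,d}\,u^a_{b,-1}.
\end{equation}
\item If $n\equiv0$, then $c_n$ acts injectively on $H^*(\cN_{n,d};\bL^j)$ for every $j$. If moreover $j\not\equiv0$ and $d\geq0$, then
\begin{equation}\label{rec 2}
(1-q^n)u^j_{n,d-1}=\sum_{\substack{a+b=n\\ b\equiv j}}t^{\delta_b-1}u^0_{a,d}\,u^0_{b,-1}
-\sum_{\substack{a+b=n\\ b\equiv0}}t^{\delta_b}(1-q^b)\,u^j_{a,d}\,u^j_{b,-1}.
\end{equation}
\end{enumerate}
In all the sums, $a$ and $b$ are positive.
\end{theorem}
\begin{proof}
We use induction on $n$. Recall that, in any fixed range of degrees, $\cN_{n,d}$ has the cohomology of $\Bun_n^d$ for $d\gg0$.

(1) By induction, \eqref{stratum} can be nonzero only if
\[
(a\equiv0\ \text{ or }\ b\equiv j)\qquad\text{and}\qquad(b\equiv0\ \text{ or }\ a\equiv-j).
\]
Each of the four combinations forces $n\equiv0$ or $j\equiv0$. If $\chi(p)\neq1$, the analogue of \eqref{stratum} for $\chi$ vanishes, since both of its factors do. So, in the cases of (1), $\bP_d$ and $\bP'_{d-1}$ have the same cohomology. The Poincar\'e series for $\cN_{n,d}$ is then independent of $d$, and it vanishes by Theorem \ref{bun thm}(1).

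(2) Take $j=0$, and use the stratification of $\bP_d$. If $L_b\neq0$, then $a\equiv0$ or $b\equiv0$. By ($\dagger$) and part (3) in lower rank, every Gysin map is injective. This proves \eqref{rec 1}, and shows that $H^*(\bP_d)\to H^*(\bP'_{d-1})$ is surjective. By the projective bundle formula, surjectivity of $\cH_n\to H^*(\cN_{n,d})$ in a range of degrees passes from $d$ to $d-1$. It holds for $d\gg0$, and so for all $d$.

Each nonzero $L_b$ has an untwisted tensor factor, so it is acyclic under $y$. The $y$-homology of $H^*(\cN_{n,d})$ thus has Poincar\'e series independent of $d$. It vanishes by Theorem \ref{bun thm}(2).

(3) Now let $n\equiv0$, and use the stratification of $Y_d$. By the Gysin sequence of a punctured vector bundle, $c_n$ acts injectively on $H^*(\cN_{n,d};\bL^j)$ if and only if this group surjects onto $H^*(Y_d;\bL^j)$. The same holds for $\cN_{n,d-1}$ and $Y'_{d-1}$.

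Suppose first that $j\equiv0$. If $L_b\neq0$, then $a\equiv b\equiv0$. So, by ($\dagger$), $H^*(Y_d)\to H^*(Y'_{d-1})$ is surjective. Assume that $H^*(\cN_{n,d})\to H^*(Y_d)$ is surjective in some degree. Then so is $H^*(\bP_d)\to H^*(Y'_{d-1})$, which factors through $H^*(\bP'_{d-1})$. The hyperplane class vanishes on $Y'_{d-1}$, so $H^*(\cN_{n,d-1})\to H^*(Y'_{d-1})$ is surjective in that degree. We conclude by descending from $d\gg0$, using Theorem \ref{bun thm}(4).

Suppose now that $j\not\equiv0$. Use the coefficients $\bL(\cE')^j$, and write a superscript $\circ$ for the generalized $1$-eigenspace of $\sigma$. By Lemma \ref{kunneth} and $n\equiv0$, the only eigenvalue of $\sigma$ on $H^*(Y'_{d-1})$ is $1$. By \eqref{hecke twist}, its only eigenvalue on $H^*(Y_d)$ is that on $\F_p(-j)$, which is not $1$. Put
\[
F_b=H^*_{\Sigma_1\cup\dots\cup\Sigma_b}(Y_d)^\circ .
\]
Then $H^*(Y_d)^\circ=0$, and the boundary map is an isomorphism
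\begin{equation}\label{boundary}
H^{*}(Y'_{d-1})\cong F_{n-1}^{*+1}.
\end{equation}
We analyse the exact triangles $F_{b-1}\to F_b\to L_b^\circ$. By (1), there are two kinds of $b$ with $L_b\neq0$.

\begin{itemize}
\item $b\equiv j$. The Gysin sequence of $\cQ_\infty\setminus0$ expresses $L_b$ in terms of \eqref{stratum} and its Tate twist by $-b$. Since $b\not\equiv0$, Lemma \ref{kunneth} shows that $L_b^\circ$ is exactly \eqref{stratum}. By Proposition \ref{thom prop}(2) and part (2) in rank $a$, the map $F_b\to L_b^\circ$ is surjective. Lifts can be taken from $H^*_{Z_b}(\Bun_n^{d-1};\bL^j)$.
\item $b\equiv0$. Here $L_b^\circ=L_b$. By (3) in rank $b$, its Poincar\'e series is $t^{\delta_b}(1-q^b)u^j_{a,d}u^j_{b,-1}$. By ($\dagger$) and (3) in rank $a$, its Gysin map is injective. The composite of $F_b\to L_b^\circ$ with that Gysin map factors through $H^*(Y_d)^\circ=0$. So $F_b\to L_b^\circ$ is zero.
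\end{itemize}

By induction on $b$, the space $F_b$ is spanned by classes coming from $H^*_{Z_b}(\Bun_n^{d-1};\bL^j)$. Now $H^*(\Bun_n^{d-1};\bL^j)=0$, and $Z_b$ is disjoint from $\cN_{n,d-1}$. So, after its support is enlarged to the complement of $\cN_{n,d-1}$, each such class is the boundary of a class on $\cN_{n,d-1}$. By \eqref{boundary}, the map $H^*(\cN_{n,d-1};\bL^j)\to H^*(Y'_{d-1})$ is surjective.

Hence $c_n$ acts injectively, and $H^*(Y'_{d-1})$ has Poincar\'e series $(1-q^n)u^j_{n,d-1}$. A stratum of the first kind adds the series of $L_b^\circ$ to that of $F_{b-1}$. One of the second kind subtracts $t$ times the series of $L_b$. With \eqref{boundary}, this gives \eqref{rec 2}.
\end{proof}

\subsection{Solving the recursion}

Call a sequence $\mathbf n=(n_1,\dots,n_r)$ of positive integers with sum $n$ \emph{$j$-admissible} if $n_1\equiv n-j$ and $n_i+n_{i+1}\equiv0$ for all $i<r$. For $j\equiv0$, let $\epsilon(\mathbf n)=\epsilon_r$, as in the introduction. For $j\not\equiv0$, such a sequence has $n\equiv0$ and $r$ even, and we put $\epsilon(\mathbf n)=-(-t)^{-r/2}$. Set
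\[
w(\mathbf n)=\frac{t^{\sum_{i<k}n_in_k}\,h_{n_1}\cdots h_{n_r}}{\prod_{i=1}^{r-1}(1-q^{n_i+n_{i+1}})}.
\]

\begin{theorem}\label{closed form}
For all $n\geq1$, $d\geq-1$ and $j$,
\[
u^j_{n,d}=\sum_{\mathbf n\ j\text{-admissible}}\epsilon(\mathbf n)\,w(\mathbf n)\,q^{(d+1)(n-n_1)+n-n_r}.
\]
For $j=0$, the case $d=-1$ is the Poincar\'e series of $H^*(\bD_n^\times;\F_p)$, and the case $d=0$ is that of $H^*(\GL_n(\Q_p);\F_p)$.
\end{theorem}
\begin{proof}
The $u^j_{n,d}$ are determined by the vanishing in Theorem \ref{hecke thm}(1), by \eqref{rec 1} and \eqref{rec 2}, and by the condition that $u^0_{n,d}\to h_n$ as $d\to\infty$. The proposed series have the required vanishing and the required limit. We check the two recursions one sequence $\mathbf n$ at a time.

Cut $\mathbf n$ after its $i$th entry into sequences $\mathbf n'$ and $\mathbf n''$, with sums $a$ and $b$. Then $\mathbf n$ is $j$-admissible if and only if $\mathbf n'$ is $(j-b)$-admissible and $\mathbf n''$ is $(j+a)$-admissible. Write $\epsilon,\epsilon',\epsilon''$ for the three coefficients. We have $\epsilon'\epsilon''=-\epsilon$, except that $\epsilon'\epsilon''=t\epsilon$ when $j\not\equiv0$ and $i$ is odd.

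Put $z_i=q^{n_1+\dots+n_i}$, with $z_0=1$. Divide every term by $w(\mathbf n)q^{d(n-n_1)+n-n_1-n_r}$. The contribution of this cut to $t^{\delta_b}u^{j-b}_{a,d}u^{j+a}_{b,-1}$ becomes $\epsilon'\epsilon''(z_{i-1}-z_{i+1})z_i$. Multiplying by $1-q^b$ replaces the last factor by $z_i-z_r$.

Equation \eqref{rec 1} is now $-\epsilon$ times the telescoping identity
\[
(z_0-z_r)(z_1-z_r)=\sum_{i=1}^{r-1}(z_{i-1}-z_{i+1})(z_i-z_r).
\]
Equation \eqref{rec 2} is $\epsilon$ times
\[
(z_0-z_r)z_1=\sum_{i\text{ odd}}(z_{i-1}-z_{i+1})z_i+\sum_{i\text{ even}}(z_{i-1}-z_{i+1})(z_i-z_r),
\]
where $0<i<r$. This follows from the previous identity, because $\sum_{i\text{ odd}}(z_{i-1}-z_{i+1})=z_0-z_r$ when $r$ is even.
\end{proof}

\subsection{Explicit examples}

Write $P_{n,p}$ for the series in Theorem \ref{thm A}.

\begin{example}
{\bf Height 2.} At $p=3$, the only admissible sequence is $(2)$. At $p=2$, there is also $(1,1)$. We get
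\[
P_{2,3}=\frac{(1+t)(1+t^3)^2}{1-t^4},\qquad
P_{2,2}=\frac{(1+t)^2(1+2t^2+2t^3+t^5)}{1-t^4}.
\]
These two groups are studied by other methods in \cite{GSS,Henn,BGH}.
\end{example}

\begin{example}
{\bf Height $p$, for odd $p$.} The admissible sequences are $(p)$ and $(1,p-2,1)$. The numerator is a difference of two squares, and the poles cancel:
\[
P_{p,p}=\bigl(1+2t^{2p-3}+2t^{2p-2}+2t^{2p-1}+t^{4p-4}\bigr)\prod_{i=1}^{p-2}(1+t^{2i-1}).
\]
This polynomial is palindromic of degree $p^2$, as Poincar\'e duality requires. The cohomology has total dimension $2^{p+1}$, twice that of $H^*(U(p);\F_p)$.
\end{example}

\begin{example}
{\bf Height 4 at the prime 3.} The admissible sequences are $(4)$ and $(2,2)$, and
\[
P_{4,3}=\frac{(1+t)(1+t^3)^2(1+t^4+2t^5+2t^7+t^8+t^{12})}{1-t^4}.
\]
The two terms of the sum have poles of order $3$ at $t=1$. Their difference has a simple pole, in agreement with the fact that $\bS_4$ has $3$-rank one.
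\end{example}

\appendix
\section{From the division algebra to the Morava stabilizer groups}\label{appendix}

Let $\Pi$ be a uniformizer of $\bD_n$ that acts on $\bS_n$, by conjugation, as the Frobenius element of $\Gal(\F_{p^n}/\F_p)$. Then $\bD_n^\times=\bS_n\rtimes\Pi^{\Z}$. Put $H=H^*(\bS_n;\F_p)$, which is finite-dimensional in each degree.

\begin{proof}[Proof of Theorem \ref{thm A}]
There is a short exact sequence
\[
0\longrightarrow H^{*-1}_\Pi\longrightarrow H^*(\bD_n^\times;\F_p)\longrightarrow (H^{*})^\Pi\longrightarrow0,
\]
and a similar one for each character of $\Pi^\Z$. By Theorem \ref{hecke thm}(1), the only eigenvalue of $\Pi$ on $H$ is $1$. Up to sign, multiplication by $y$ on the middle term is induced by the natural map $H^\Pi\to H_\Pi$. By the acyclicity in Theorem \ref{hecke thm}(2), that map is bijective. So the nilpotent operator $\Pi-1$ has kernel disjoint from its image, and is therefore zero.

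It follows that $H\cong H^*(\bD_n^\times;\F_p)/(y)$, with Poincar\'e series $u^0_{n,-1}/(1+t)$. Semilinear representations of $\Gal(\F_{p^n}/\F_p)$ have no higher cohomology. Hence
\[
H^*(\bG_n;\F_{p^n})=(H\otimes\F_{p^n})^{\Gal(\F_{p^n}/\F_p)}=H .
\]
Now apply Theorem \ref{closed form} with $j=0$ and $d=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}]
The isomorphism with $H$ has just been shown.

If $p>n+1$, the only admissible sequence is $(n)$. So the surjection $\cH_n\to H^*(\bD_n^\times;\F_p)$ is bijective. In Case 1 of the proof of Theorem \ref{bun thm}, we saw that $\cH_n=\Lambda(y,x_1,\dots,x_{2n-1})$. This gives (1).

Suppose that $p\leq n+1$. In an admissible sequence of length $r>1$, the number $n-n_r$ is a positive multiple of $p-1$. Its term in Theorem \ref{thm A} is therefore divisible by $t^{2p-1}$. By \eqref{def of h}, the remaining term $h_n/(1+t)$ is $\prod_{i=1}^n(1+t^{2i-1})$ times a series $1+t^{2p-3}+O(t^{2p-2})$. This gives (2).

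Finally, $H$ is isomorphic, up to a shift, to the submodule $y\,H^*(\bD_n^\times;\F_p)$. If $p-1$ divides $n$, then $c_n$ acts injectively on this submodule, by Theorem \ref{hecke thm}(3). This gives (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} J. Ansch\"utz, A.-C. Le Bras, and L. Mann. A 6-functor formalism for solid quasi-coherent sheaves on the Fargues--Fontaine curve. arXiv:2412.20968.

\bibitem{AB} M. F. Atiyah and R. Bott. The Yang--Mills equations over Riemann surfaces. {\em Philos. Trans. Roy. Soc. London Ser. A}, 308:523--615, 1983.

\bibitem{BMR} T. Barthel, L. Mann, R. Ray, T. M. Schlank, A. Senger, J. Weinstein, and X. Zhou. On the chromatic splitting conjecture in coheight 1. arXiv:2611.27879.

\bibitem{BSSW} T. Barthel, T. M. Schlank, N. Stapleton, and J. Weinstein. On the rationalization of the $K(n)$-local sphere. arXiv:2402.00960.

\bibitem{BGH} A. Beaudry, P. G. Goerss, and H.-W. Henn. Chromatic splitting for the $K(2)$-local sphere at $p=2$. {\em Geom. Topol.}, 26:377--476, 2022.

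\bibitem{BGL} E. Bifet, F. Ghione, and M. Letizia. On the Abel--Jacobi map for divisors of higher rank on a curve. {\em Math. Ann.}, 299:641--672, 1994.

\bibitem{DL} A. Dotto and B. V. Le Hung. Cohomology of $p$-adic Chevalley groups. arXiv:2507.13500.

\bibitem{Fa} L. Fargues. Simple connexit\'e des fibres d'une application d'Abel--Jacobi et corps de classes local. {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 53:89--124, 2020.

\bibitem{FS} L. Fargues and P. Scholze. Geometrization of the local Langlands correspondence. arXiv:2102.13459.

\bibitem{GSS} V. Gorbounov, S. F. Siegel, and P. Symonds. The cohomology of the Morava stabilizer group $\mathbb{S}_2$ at the prime 3. {\em Proc. Amer. Math. Soc.}, 126:933--941, 1998.

\bibitem{HaM} D. Hansen and L. Mann. $p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence. arXiv:2207.04073.

\bibitem{HN} G. Harder and M. S. Narasimhan. On the cohomology groups of moduli spaces of vector bundles on curves. {\em Math. Ann.}, 212:215--248, 1975.

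\bibitem{Henn} H.-W. Henn. Centralizers of elementary abelian $p$-subgroups and mod-$p$ cohomology of profinite groups. {\em Duke Math. J.}, 91:561--585, 1998.

\bibitem{HeM} C. Heyer and L. Mann. 6-functor formalisms and smooth representations. arXiv:2410.13038.

\bibitem{KS} M. B. Kang and A. Salch. The mod $p$ cohomology of the Morava stabilizer group at large primes. arXiv:2410.24171.

\bibitem{La} M. Lazard. Groupes analytiques $p$-adiques. {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, 26, 1965.

\bibitem{Mann} L. Mann. A $p$-adic 6-functor formalism in rigid-analytic geometry. arXiv:2206.02022.

\bibitem{PY} G. Pignon-Ywanne. Mod $p$ Poincar\'e duality for $p$-adic period domains. arXiv:2512.25029.

\bibitem{SS} P. Schneider and C. Sorensen. Duals and admissibility in natural characteristic. {\em Represent. Theory}, 27:30--50, 2023.

\bibitem{ECD} P. Scholze. \'Etale cohomology of diamonds. arXiv:1709.07343.

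\bibitem{Six} P. Scholze. Six-functor formalisms. arXiv:2510.26269.

\bibitem{Sy} P. Symonds. The Tate--Farrell cohomology of the Morava stabilizer group $S_{p-1}$ with coefficients in $E_{p-1}$. {\em Contemp. Math.}, 346, 2004.

\bibitem{Za} D. Zagier. Elementary aspects of the Verlinde formula and of the Harder--Narasimhan--Atiyah--Bott formula. {\em Israel Math. Conf. Proc.}, 9:445--462, 1996.

\end{thebibliography}

\end{document}
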